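# Fractional load balancing for every monotone norm with Õ(n + d/ε) oracle calls

Claude

*Autonomous unpublished manuscript*

**Abstract.** In fractional load balancing, $n$ customers share $d$ resources, each customer is accessed through a linear minimization oracle, and we minimize a norm of the total load. The best known near-linear bound for a $(1+\varepsilon)$-approximation is $\tilde O((n+d)/\varepsilon^2)$ oracle calls, known for $\ell_\infty$ and recently for ordered norms. We prove that $\tilde O(n+d/\varepsilon)$ calls suffice for every monotone norm. This is new even for $\ell_\infty$. For oracles that are approximate in expectation, the bound is optimal up to a logarithm among Dantzig–Wolfe-type algorithms. For exact oracles, we show that $\varepsilon\approx d/n$ is the threshold for solvability with a near-linear number of calls. The method also minimizes an average of $n$ nonsmooth Lipschitz convex functions with $\tilde O(n+\sqrt d/\varepsilon)$ subgradient queries.

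## 1. Introduction

Let $X_1,\dots,X_n\subseteq\mathbb R^d_{\ge0}$ be nonempty closed convex sets. Let $\|\cdot\|$ be a monotone norm, meaning that $|x|\le|x'|$ coordinatewise implies $\|x\|\le\|x'\|$. We want to approximate

$$\mathrm{OPT}=\min\Big\{\Big\|\sum_c x_c\Big\| : x_c\in X_c\Big\}.$$

Given prices $y\ge0$, the oracle of customer $c$ returns a *column* $s\in X_c$. We call the oracle *$\tau$-approximate* if, conditionally on the past,

$$\mathbb E\langle s,y\rangle\le\tau\inf_{x\in X_c}\langle x,y\rangle .$$

This covers exact oracles ($\tau=1$) as well as deterministic and randomized approximation algorithms. Throughout, $0<\varepsilon\le1/2$, and $\tilde O$ hides factors polylogarithmic in $n,d,1/\varepsilon$.

### Previous results

| Objective | Oracle calls | Reference |
|---|---|---|
| $\ell_\infty$, concurrent flow | $\tilde O((n+d)/\varepsilon^2)$ | Garg–Könemann [1] |
| $\ell_\infty$ | $\tilde O((n+d)/\varepsilon^2)$ | Müller–Radke–Vygen [2], Blankenburg [3] |
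| ordered norms | $O((n+d)(\varepsilon^{-2}+\log\log d)\log(n+d))$ | Blankenburg–Ellerbrock–Kesselheim–Vygen [4] |
| monotone norms, exact oracles | $\tilde O(nd)$ | cutting planes on the dual, e.g. [5] |
| **monotone norms** | $\tilde O(n+d/\varepsilon)$ | **Theorem 1** |

Bienstock and Iyengar [6] obtain a $1/\varepsilon$ dependence for packing, but use stronger oracles.

The factor $\varepsilon^{-2}$ has been regarded as best possible [4], because of a lower bound of Klein and Young [7]. That bound never exceeds $d$, so it does not force the product $d\,\varepsilon^{-2}$. The lower bound $\Omega((n+d)\varepsilon^{-2}\log d)$ of [3] applies to a restricted class of algorithms.

### New results

**Theorem 1.** For every monotone norm and all $\tau$-approximate oracles, each of the following two algorithms finds, with probability at least $2/3$, a solution of norm at most $(1+\varepsilon)\tau\,\mathrm{OPT}$.

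**(a)** Algorithm A makes
$$O\Big((n+d)\log\frac d\varepsilon+\frac d\varepsilon\log\frac1\varepsilon\Big)$$
oracle calls. Given evaluation oracles for the norm and its dual, its other work is polynomial in $n$, $d$, $1/\varepsilon$ and the encoding length of the data.

**(b)** Algorithm B makes $O\big((n+d)\log\frac d\varepsilon+\frac d{\varepsilon^2}\log\frac1\varepsilon\big)$ calls. For ordered norms it uses $O(d\log\frac{nd}\varepsilon)$ arithmetic operations per call.

The best of $O(\log(1/\xi))$ runs succeeds with probability $1-\xi$. Part (a) is the main result, but its polynomial overhead is large. Part (b) removes the factor $\varepsilon^{-2}$ from $n$ while keeping the near-linear overhead of [4].

As in [7], a *Dantzig–Wolfe-type* algorithm builds its solution from oracle answers. Precisely, we require each output $x_c$ to be a convex combination of columns returned for $c$.

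**Theorem 2.** The following worst-case bounds hold for $\ell_\infty$ and success probability $2/3$.

**(a)** Fix $\tau>1$. For all $n,d,\varepsilon$, a Dantzig–Wolfe-type algorithm needs $\Omega(n+d/\varepsilon)$ calls to $\tau$-approximate oracles to reach $(1+\varepsilon)\tau\,\mathrm{OPT}$.

**(b)** There is an absolute constant $C$ with the following property. Let $k\ge1$ and $n\ge2$ be integers, and suppose
$$n\ge d\ge Ck^2\ln n,\qquad \varepsilon\le \frac{d}{Cnk^{5/2}\ln^{3/2}n}.$$
Then any algorithm needs $\Omega(nk)$ calls to exact oracles, even to output a number in $[\mathrm{OPT},(1+\varepsilon)\mathrm{OPT}]$.

Part (a) uses a randomized oracle. For exact oracles and $n\ge d\ge n^{\Omega(1)}$, the two theorems locate a threshold. If $\varepsilon\ge d/n$, then $\tilde O(n)$ calls suffice. If $\varepsilon\le n^{-\Omega(1)}d/n$, then $n^{1+\Omega(1)}$ calls are necessary.

The method also applies to general nonsmooth finite sums. Let $F=\frac1n\sum_c f_c$, where each $f_c:\mathbb R^d\to\mathbb R$ is convex and 1-Lipschitz. A query returns the value and a subgradient of one $f_c$ at one point. We minimize $F$ over the Euclidean unit ball to additive error $\varepsilon$. The standard bounds are $O(\varepsilon^{-2})$ by stochastic subgradient descent and $\tilde O(nd)$ by cutting planes. Known improvements use smoothness or proximal oracles [8], or components that depend on few coordinates [9].

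**Theorem 3.**

**(a)** Expected error $\varepsilon$ can be achieved with $\tilde O(n+\sqrt d/\varepsilon)$ queries, in time polynomial in $n,d,1/\varepsilon$.

**(b)** Let $n,d,k$ be as in Theorem 2(b), and let $\varepsilon\le\sqrt d/(Cnk^{3/2}\sqrt{\ln n})$. Then $\Omega(nk)$ queries are needed to achieve error $\varepsilon$ with probability $2/3$.

### Idea and credits

The columns found so far define a concave upper model of the dual objective. We put a Gibbs density on the prices according to this model, and query one random customer at its centroid. A Grünbaum-type inequality shows that the new column lowers the free energy by an amount governed by that customer's share of the duality gap. With the right sampling weights, the expected gap shrinks by a constant factor every $\tilde O(n+d/\varepsilon)$ calls. No stability of the prices is needed, whereas stability is what restricts [4] to ordered norms.

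Centroid cuts and Gibbs densities are classical tools in optimization [10, 11], and [9] combines centroids with an adaptive choice of component. Algorithm B combines the logarithmic potential of [12] with block Frank–Wolfe steps [13]. The need for non-uniform sampling is pointed out in [4]. Our exact-oracle lower bound adapts the chain constructions of [8, 14] and the "wall" of [15].

## 2. A common phase structure

Let $K$ be the nonnegative part of the dual unit ball. It is a convex body, it is down-closed in the orthant, and $\|x\|=\max_{y\in K}\langle x,y\rangle$ for $x\ge0$. If $s_c$ denotes the answer that customer $c$ would give at $y\in K$, then

$$\sum_c\mathbb E\langle s_c,y\rangle\le\tau\,\mathrm{OPT}.\tag{1}$$

Put $\zeta=\varepsilon/2000$ and $\Gamma=e^\zeta\tau\,\mathrm{OPT}$. The algorithms do not know $\Gamma$. Each algorithm defines an ideal price $\bar y\in K$ and queries at a *valid* price $y$, meaning that

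$$e^{-\zeta}\bar y\le y\le\bar y .$$

Valid prices lie in $K$.

The state of either algorithm represents a feasible solution, whose norm we call $M$. If $M=0$, we stop. To initialize, query every customer at $\nu=(\|e_1\|,\dots,\|e_d\|)$. Since $\|x\|\le\langle x,\nu\rangle\le d\|x\|$ for $x\ge0$, initially $\mathbb EM\le d\,\Gamma$.

A *phase* has a parameter $\delta\in[\zeta,1/600]$. If it starts at value $M_0$, it computes a number $U\in[M_0,2M_0]$ and sets

$$\lambda=\frac{d\ln(1/\delta)}{\delta U}.$$

For each algorithm we will define a potential $\Phi$ and a number $N\ge1$, fixed during the phase, with two properties.

- **(P1)** At all times, $(1-\delta)M-\delta U\le\Phi\le M$.
- **(P2)** Each step makes one oracle call and decreases $\Phi$ by at least a random amount $D\in[0,1/\lambda]$, where $\mathbb E[D\mid\text{past}]\ge(\Phi-\Gamma-48\delta U)/N$.

A phase lasts $\lceil3N\rceil$ steps. Because $\Phi$ does not increase, (P1) gives $M\le2U$ throughout the phase. We run $J=\lceil\log_4(d/\zeta)\rceil$ phases, with parameters

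$$\delta_j=\min\{1/600,\;2^{J-j}\zeta\},\qquad j=1,\dots,J.$$

**Lemma 4.** Under (P1) and (P2), the final value satisfies $e^\zeta M\le(1+\varepsilon)\tau\,\mathrm{OPT}$ with probability at least $3/4$.

*Proof.* Condition on the start of a phase, and let $\Delta=(\Phi-\Gamma-48\delta U)_+$. Write $\Delta'$ for its value one step later. If $\Delta\ge1/\lambda$, then $D\le\Delta$, so $\mathbb E\Delta'\le(1-1/N)\Delta$. Otherwise $\Delta'\le\Delta<1/\lambda$. In both cases,

$$\mathbb E\Delta'\le(1-1/N)\Delta+1/(\lambda N).$$

At the end of the phase we therefore have $\mathbb E\Delta\le e^{-3}(M_0-\Gamma)_++1/\lambda$.

Now use $1/\lambda\le\delta U$, $M\le\Phi+3\delta U$ and $U\le2\Gamma+2(M_0-\Gamma)_+$. They give

$$\mathbb E(M-\Gamma)_+\le e^{-3}(M_0-\Gamma)_++52\delta U\le\tfrac14(M_0-\Gamma)_++104\,\delta\,\Gamma .$$

After all phases,

$$\mathbb E(M-\Gamma)_+\le4^{-J}d\,\Gamma+104\,\zeta\Gamma\sum_{i\ge0}2^{-i}\le209\,\zeta\Gamma .$$

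By Markov's inequality, $M\le(1+836\zeta)\Gamma$ with probability at least $3/4$. In that case $e^\zeta M\le e^{838\zeta}\tau\,\mathrm{OPT}\le(1+\varepsilon)\tau\,\mathrm{OPT}$. ∎

## 3. Algorithm A: proof of Theorem 1(a)

The first assertion of the next lemma is a standard functional form of Grünbaum's inequality.

**Lemma 5.** Let $\mu$ have a log-concave probability density on a convex body. Let $W$ be continuous and concave on that body, and put $v=(\mathbb E_\mu W)_+$. Then $\mu(W\ge\mathbb E_\mu W)\ge1/e$, and for every $\alpha>0$,

$$-\ln\mathbb E_\mu e^{-\alpha W_+}\ \ge\ \frac{\alpha v}{e(1+\alpha v)} .$$

*Proof.* Prékopa's theorem [16] states that $\mu(tA+(1-t)A')\ge\mu(A)^t\mu(A')^{1-t}$ for convex sets $A,A'$ and $t\in(0,1)$. Applied to superlevel sets of $W$, it shows that $\psi(t)=\ln\mu(W\ge t)$ is concave.

For any random variable $W$ we have $\mu(e^{\psi(W)}\le u)\le u$, so $\mathbb E\psi(W)\ge-1$. Jensen's inequality gives $\psi(\mathbb EW)\ge-1$, which is the first assertion.

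It follows that $\mathbb Ee^{-\alpha W_+}\le1-(1-e^{-\alpha v})/e$. Finish with $-\ln(1-t)\ge t$ and $1-e^{-t}\ge t/(1+t)$. ∎

**State.** The algorithm keeps the set $S_c$ of all columns received from customer $c$. Define

$$g_c(y)=\min_{s\in S_c}\langle s,y\rangle,\qquad G=\sum_cg_c,\qquad M=\max_KG .$$

By the minimax theorem, $M$ is the value of the restricted problem

$$\min\Big\{\Big\|\sum_cx_c\Big\|:x_c\in\operatorname{conv}S_c\Big\}.\tag{2}$$

Let $\mu$ be the probability measure on $K$ with density proportional to $e^{\lambda G}$. It is log-concave. The ideal price $\bar y$ is its mean.

**One step.**

1. Compute a valid price $y$.
2. Choose $c$ with probability proportional to $1+\lambda g_c(y)$.
3. Query $c$ at $y$ and add the answer to $S_c$.

After the last phase, solve (2) within a factor $e^\zeta$ and output the solution.

For the analysis, set

$$\Phi=\frac1\lambda\ln\Big(\frac1{\operatorname{vol}K}\int_Ke^{\lambda G}\Big),\qquad N=6(n+\lambda U).$$

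**Proof of (P1).** The relative entropy of $\mu$ with respect to the uniform measure on $K$ equals $\lambda(\mathbb E_\mu G-\Phi)$. It is nonnegative, so

$$\Phi\le\mathbb E_\mu G\le M.\tag{3}$$

Let $y^*$ maximize $G$. Since $G$ is concave and nonnegative, $G\ge(1-\delta)M$ on $(1-\delta)y^*+\delta K$. This subset of $K$ has relative volume $\delta^d$. Hence

$$\Phi\ge(1-\delta)M-\frac d\lambda\ln\frac1\delta=(1-\delta)M-\delta U .$$

**Proof of (P2).** Suppose that $c$ is chosen and returns $s_c$. The function $W=g_c-\langle s_c,\cdot\rangle$ is concave, and the step replaces $G$ by $G-W_+$. Thus $\Phi$ decreases by exactly $-\frac1\lambda\ln\mathbb E_\mu e^{-\lambda W_+}$. By Lemma 5, this is at least

$$D=\frac{v_c}{e(1+\lambda v_c)}\le\frac1\lambda,\qquad\text{where } v_c=\big(\mathbb E_\mu g_c-\langle s_c,\bar y\rangle\big)_+ .$$

Nonnegativity of the columns, Jensen's inequality and validity of $y$ give

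$$v_c\le\mathbb E_\mu g_c\le g_c(\bar y)\le2g_c(y).$$

So $D\ge v_c/\big(2e(1+\lambda g_c(y))\big)$, and the factor $1+\lambda g_c(y)$ cancels against the sampling weight of $c$. The weights sum to $n+\lambda G(y)\le n+\lambda U$, because $M$ never increases. Therefore

$$\mathbb ED\ \ge\ \frac1N\sum_c\mathbb Ev_c\ \ge\ \frac1N\Big(\mathbb E_\mu G-\sum_c\mathbb E\langle s_c,\bar y\rangle\Big)\ \ge\ \frac{\Phi-\Gamma}N .$$

The last inequality uses (1), (3) and $\bar y\le e^\zeta y$. This proves (P2).

**Number of calls.** Phase $j$ makes $O(n+d\,\delta_j^{-1}\log(1/\delta_j))$ calls. The parameters $\delta_j$ are first constant and then decrease geometrically to $\zeta$. Summing over the phases gives the stated bound.

**Implementation.** The computation of $U$ and of the final solution are instances of the explicit convex program (2), which the ellipsoid method solves to the required accuracy.

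It remains to compute valid prices. Rescale the coordinates so that $\|e_i\|=1$. Then $K$ contains $\operatorname{conv}\{0,e_1,\dots,e_d\}$ and lies in $[0,1]^d$. Moreover, $0\le\lambda G\le\lambda U=\operatorname{poly}(d/\varepsilon)$ on $K$.

We use the following consequence of [17]. Suppose a convex body has a membership oracle and known inner and outer balls with radius ratio $R$, and $\phi$ is an evaluable concave function on it with values in $[0,B]$. Then the density proportional to $e^\phi$ can be sampled within total variation distance $\xi$ in time $\operatorname{poly}(d,R,B,1/\xi)$.

Each coordinate of a sample from $\mu$ is a nonnegative log-concave random variable, so its standard deviation is at most its mean. By Chebyshev's inequality, an average of $\operatorname{poly}(n,d,1/\varepsilon)$ samples is within a factor $e^{\pm\zeta/2}$ of $\bar y$ in every coordinate. We can make the total failure probability over all steps at most $1/12$. Multiplying the average by $e^{-\zeta/2}$ gives a valid price.

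Apply Lemma 4 to the run in which any invalid estimate is replaced by $\bar y$. The actual run differs from it with probability at most $1/12$, so it succeeds with probability at least $2/3$. ∎

## 4. Algorithm B: proof of Theorem 1(b)

The state is one point $x_c\in X_c$ for each customer. Let $x=\sum_cx_c$ and $M=\|x\|$. Put $L(y)=\sum_i\ln y_i$, let $y^0$ maximize $L$ on $K$, and define

$$\Phi(x)=\max_{y\in K}\Big\{\langle x,y\rangle+\frac{L(y)-L(y^0)}\lambda\Big\},\qquad N=2\Big(n+\frac{2\lambda U}\delta\Big).\tag{4}$$

The ideal price $\bar y$ is the maximizer in (4).

**One step.**

1. Compute a valid price $y$. Write $p_c=\langle x_c,y\rangle$ and $w_c=1+\lambda p_c/\delta$.
2. Choose $c$ with probability proportional to $w_c$, and query it at $y$ to obtain $s_c$.
3. If $\langle s_c,y\rangle<(1-12\delta)p_c$, add $u=(s_c-x_c)/w_c$ to $x_c$.

Since $w_c\ge1$, the point $x_c$ stays in $X_c$.

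**Proof of (P1).** Clearly $\Phi\le\langle x,\bar y\rangle\le M$. For the lower bound, take $y^*\in K$ with $\langle x,y^*\rangle=M$ and evaluate (4) at $(1-\delta)y^*+\delta y^0$.

**Proof of (P2).** Write an arbitrary positive $y'\in K$ as $y'_i=r_i\bar y_i$. Optimality of $\bar y$ gives $\lambda\langle x,y'-\bar y\rangle\le\sum_i(1-r_i)$. Suppose that $t_i=\lambda u_i\bar y_i$ satisfies $|t_i|\le1/2$ for all $i$. Then

$$\lambda\big(\Phi(x+u)-\Phi(x)\big)\le\sum_i\max_{r>0}\,(t_ir+\ln r+1-r)=-\sum_i\ln(1-t_i)\le\sum_i(t_i+t_i^2).$$

In an accepted step, $\langle|u|,\bar y\rangle\le3p_c/w_c\le3\delta/\lambda$, so the condition on the $t_i$ holds. Since also $0\le\bar y-y\le\delta\bar y$, we get

$$\Phi(x+u)-\Phi(x)\le\langle u,y\rangle+\delta\langle|u|,\bar y\rangle+\lambda\langle|u|,\bar y\rangle^2\le\frac{\langle s_c,y\rangle-(1-12\delta)p_c}{w_c}.$$

We may therefore take $D=\big((1-12\delta)p_c-\langle s_c,y\rangle\big)_+/w_c\le1/\lambda$.

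We have $e^{-\zeta}\Phi\le\sum_cp_c\le2U$ and $\sum_cw_c\le N/2$. By (1),

$$\mathbb ED\ge\frac2N\big(e^{-\zeta}(\Phi-\Gamma)-24\delta U\big).$$

This implies (P2) when $\Phi\ge\Gamma$, and (P2) is trivial otherwise. Lemma 4 gives correctness. Phase $j$ makes $O(n+d\,\delta_j^{-2}\log(1/\delta_j))$ calls, and these sum to the stated bound.

**Choosing the customer.** The distribution of $c$ is a mixture of the uniform distribution and the $d$ distributions proportional to $(x_{c,i})_c$. Keep a binary tree of partial sums for each resource $i$. Sampling and updating then take $O(d\log(2n))$ operations.

**Prices for ordered norms.** Let $\|x\|=\sum_i\beta_ix_i^\downarrow$, where $x^\downarrow$ is the decreasing rearrangement of $x\geq 0$. Scale so that $1=\beta_1\ge\dots\ge\beta_d\ge0$, and sort $x$ in decreasing order. Let $z$ minimize $\sum_i\phi_i(z_i)$ subject to $z_1\ge\dots\ge z_d$, where

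$$\phi_i(t)=\beta_it-\lambda^{-1}\ln(t-x_i).$$

Put $\hat y_i=1/(\lambda(z_i-x_i))$. Shifting a prefix of $z$ shows that $\sum_{i\le j}\hat y_i\le\sum_{i\le j}\beta_i$, with equality if $z_j>z_{j+1}$ or $j=d$.

The vector $\hat y$ is nonincreasing wherever $z$ is constant. At a jump of $z$, we have $\hat y_j\ge\beta_j\ge\beta_{j+1}\ge\hat y_{j+1}$. Hence $\hat y\in K$ and $\langle z,\hat y\rangle=\|z\|$. Since $z$ is the gradient of the objective in (4) at $\hat y$, it follows that $\hat y=\bar y$. Moreover,

$$x_i+1/\lambda\le z_i\le\|z\|\le2U+d/\lambda .$$

So upper estimates of the $z_i$ with error at most $\zeta/\lambda$ give a valid price.

We find these estimates by simultaneous bisection, as in [18]. The optimality conditions show that $\{i:z_i>t\}$ is the shortest prefix minimizing $\sum_{i\le j,\;x_i<t}\phi_i'(t)$, among the prefixes that contain all $i$ with $x_i\ge t$. Thus the indices whose values lie in a common interval can be split at its midpoint by one scan. Each round of bisection costs $O(d)$, and $O(\log(d/\varepsilon))$ rounds suffice. ∎

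## 5. Nonsmooth finite sums: proof of Theorem 3(a)

Now let $K$ be the Euclidean unit ball, and let $F^*=\min_KF$. First query every $f_c$ at $0$. Let $g_c\le f_c$ be the maximum of the tangent planes of $f_c$ seen so far. Define

$$G=\frac1n\sum_cg_c,\qquad V(y)=G(y)+\frac\varepsilon2\|y\|_2^2,\qquad\lambda=\frac{d\ln(1/\varepsilon)}\varepsilon .$$

Let $\mu$ have density proportional to $e^{-\lambda V}$ on $K$. Each step queries a uniformly random $f_c$ at the mean $\bar y$ of $\mu$.

Set $\Phi=-\frac1\lambda\ln\big(\frac1{\operatorname{vol}K}\int_Ke^{-\lambda V}\big)$. As in Section 3, relative entropy gives $\Phi\ge\mathbb E_\mu G$. Shrinking $K$ by a factor $\varepsilon$ towards a minimizer of $F$ gives $\Phi\le F^*+4\varepsilon$. Initially $\Phi\ge F^*-2$.

Put $\sigma=(\lambda\varepsilon)^{-1/2}$. Since $\lambda V$ is $\sigma^{-2}$-strongly convex, Gaussian concentration [19] gives, for every 2-Lipschitz $W$ and every $\theta$,

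$$\mathbb E_\mu e^{-\theta(W-\mathbb E_\mu W)}\le e^{2\theta^2\sigma^2}.\tag{5}$$

Let $W$ be the new tangent plane minus $g_c$. It is concave and 2-Lipschitz, with mean $v_c=f_c(\bar y)-\mathbb E_\mu g_c$. With $\alpha=\lambda/n$, the step increases $\lambda\Phi$ by $-\ln\mathbb E_\mu e^{-\alpha W_+}$. We claim that

$$-\ln\mathbb E_\mu e^{-\alpha W_+}\ge\frac{\alpha v_c}{e(1+4\alpha\sigma)}.\tag{6}$$

For $v_c\le4\sigma$, this follows from Lemma 5. For $v_c>4\sigma$, take $\theta=\alpha/(1+\alpha\sigma)$. Then $\alpha W_+\ge\theta W$ and $\theta\sigma\le1$. By (5), the left side of (6) is at least $\theta v_c-2\theta^2\sigma^2\ge\theta v_c/2$, which proves the claim.

Averaging (6) over $c$ yields

$$\mathbb E[\Phi_{t+1}-\Phi_t\mid\text{past}]\ge\frac{F(\bar y_t)-\Phi_t}N,\qquad N=e(n+4\lambda\sigma)=O\Big(n+\frac{\sqrt{d\ln(1/\varepsilon)}}\varepsilon\Big).$$

Put $\rho=1-1/N$ and $T=\lceil N\ln(1/\varepsilon)\rceil$. Unrolling the recursion gives

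$$\frac1N\sum_{t<T}\rho^{T-1-t}\,\mathbb E[F(\bar y_t)-F^*]\le4\varepsilon+2\rho^T\le6\varepsilon .$$

The weights on the left sum to $1-\rho^T\ge1/2$. By convexity, the corresponding weighted average of the $\bar y_t$ has expected error at most $12\varepsilon$.

For polynomial time, use [17] to find a point $y\in K$ with $\mathbb E\|y-\bar y\|_2\le\varepsilon$, and query there instead. Then $v_c\ge f_c(y)-\|y-\bar y\|_2-\mathbb E_\mu g_c$, which adds only $O(\varepsilon)$ to the error. Rescaling $\varepsilon$ finishes the proof. ∎

## 6. Lower bounds

### 6.1 Proof of Theorem 2(a)

Every customer must be queried, which takes $n$ calls. Let $X_1=\{x:x\ge\mathbf 1\}$, and let all other sets be $\{0\}$. Then $\mathrm{OPT}=1$. Put

$$g=\tau-1,\qquad a=\tau(1+2\varepsilon),\qquad p=\frac{2\varepsilon\tau}{2\varepsilon\tau+g/2}\le\frac{4\varepsilon\tau}g .$$

With probability $1-p$, the first oracle returns $a\mathbf 1$. Otherwise it returns the *good* column $\mathbf 1+\frac{gd}2e_i$, where $i$ is a cheapest resource. Its expected cost is at most $\big((1-p)a+p(1+g/2)\big)\sum_iy_i=\tau\sum_iy_i$, so it is $\tau$-approximate.

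Consider a convex combination that puts total weight $t$ on at most $gd/(4\tau)$ good columns. Its largest coordinate is at least $(1-t)a+t(1+2\tau)>(1+\varepsilon)\tau$. So a successful run receives more than $gd/(4\tau)$ good columns. In $Q$ calls, their expected number is at most $pQ$. Markov's inequality gives $Q\ge g^2d/(24\tau^2\varepsilon)$. ∎

### 6.2 A hidden chain

Choose a large constant $C_0$, and then choose $C$ large in terms of $C_0$. Set

$$\theta=\frac1{20k},\quad\kappa=2\theta^2\sqrt k,\quad r=\lceil C_0k^2\ln n\rceil,\quad m=\Big\lfloor\frac d{2r}\Big\rfloor,\quad h=\Big\lfloor\frac nm\Big\rfloor,\quad q=\frac{hk}{200}.$$

Then $k\kappa=1/(200\sqrt k)$, $\;2r\le h\le4nr/d$, and $mq\ge nk/400$.

A *gadget* has $h$ members. Choose uniformly random orthonormal vectors $v_1,\dots,v_k\in\mathbb R^r$. Independently, choose uniformly random distinct members $c_1,\dots,c_{k+1}$. Members have the following *options* $(b,w)\in\mathbb R\times\mathbb R^r$.

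- Every member has the option $(0,0)$.
- Every member has all *decoys* $(\kappa,w)$ with $\|w\|_2\le2\theta$ and $|\langle w,v_j\rangle|\le2\theta^2$ for all $j$.
- Member $c_j$ also has *link* $j$. Link 1 is $(-1/\sqrt k,-v_1)$. Link $j$ is $(\kappa,v_{j-1}-v_j)$ for $2\le j\le k$. Link $k+1$ is $(\kappa,v_k)$.

This gadget is *closed*. Deleting link $k+1$ makes it *open*. Two facts follow directly from the definitions.

- **(F1)** The unit vector $z^*=k^{-1/2}\sum_jv_j$ satisfies $\langle w,z^*\rangle\le b$ for every option of the open gadget.
- **(F2)** The $k+1$ links sum to $(b,0)$ with $b\le-1/(2\sqrt k)$.

A query $(c,a,z)$ returns an option of member $c$ that maximizes $\langle w,z\rangle-ab$. It returns the lexicographically first best non-link option, unless a link is strictly better.

**Lemma 6.** Suppose an algorithm makes at most $q$ queries and then outputs a vector $\hat z$. With probability at least $0.95$, its runs on the open and the closed gadget coincide and $|\langle v_k,\hat z\rangle|\le\theta\|\hat z\|_2$.

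*Proof.* Fix the algorithm's coins, and run it against the following simulator. The simulator has a level $\ell$, initially $0$. If $\ell<k$ and member $c_{\ell+1}$ is queried, it increments $\ell$ before answering. It answers using only links $1,\dots,\ell$, and imposes the decoy constraints only for $v_1,\dots,v_\ell$.

*The level is unlikely to reach $k$.* When level $\ell<k$ begins, $c_{\ell+1}$ is uniform among at least $h/2$ members. The answers do not depend on it until it is queried. So this level ends within $h/100$ queries with probability at most $1/50$. To reach level $k$ in $q$ queries, at least $k/2$ levels must end this quickly. By Markov's inequality, that has probability at most $0.04$.

*Unrevealed vectors are nearly orthogonal to the run.* Consider a query answered at level $\ell$. Let $z^\perp$ be the component of $z$ orthogonal to $v_1,\dots,v_\ell$, and let $(b,w)$ be the simulator's best non-link option. Given the members $c_j$, the event that this query is answered at level $\ell$ is determined by $v_1,\dots,v_\ell$. On that event, so are $z^\perp$ and $w$.

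Conditionally, each $v_j$ with $j>\ell$ is uniform on the unit sphere of a subspace of dimension at least $r/2$. By the spherical cap bound, each of the inequalities

$$|\langle v_j,z^\perp\rangle|\le\theta\|z^\perp\|_2,\qquad|\langle v_j,w\rangle|\le\theta\|w\|_2\qquad(j>\ell)\tag{7}$$

fails with probability at most $2e^{-r\theta^2/4}\le2n^{-C_0/1600}$. The same holds for the inequality on $\hat z$ if the final level is below $k$. For large $C_0$, the union of these failures has probability at most $0.01$.

*Outside these events, the simulation is exact.* By (7), $(b,w)$ is an option of the real gadget. The real non-link options form a subset of the simulated ones, so $(b,w)$ is also the real best non-link option.

Suppose that the queried member owns a link $j>\ell$. Then $j\ge\ell+2$ by the rule for levels, so the link involves only unrevealed vectors. By (7), its value is at most $2\theta\|z^\perp\|_2-a\kappa$. The simulated decoy $(\kappa,2\theta z^\perp/\|z^\perp\|_2)$ attains this value; if $z^\perp=0$, use $(\kappa,0)$. Hence the link is not strictly better than $(b,w)$, and both real gadgets answer as the simulator does. ∎

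In the next two proofs we use $m$ independent gadgets and suppose that the algorithm makes at most $mq/20$ queries. Note that $mq/20\ge nk/8000$. Let $i$ be a uniformly random gadget. In a run that is independent of $i$, gadget $i$ receives more than $q$ queries with probability at most $0.05$. We apply Lemma 6 to gadget $i$, treating the other gadgets as part of the algorithm and stopping before the limit $q$ is exceeded.

### 6.3 Proof of Theorem 2(b)

Give each gadget its own $h$ customers and $2r$ resources. Any remaining customers have $X_c=\{0\}$. Put $R=1+2\theta\sqrt r=O(\sqrt{\ln n})$. Map each option $(b,w)$ to the load vector

$$(R+b)\mathbf 1+\sqrt r\,(w,-w)\in\mathbb R^{2r},$$

and let $X_c$ be the convex hull of the load vectors of member $c$.

With probability at least $0.99$, all vectors $v_j$ in all gadgets satisfy $\|v_j\|_\infty\le\theta$. Then all loads are nonnegative and the instance is legal. An exact oracle call at prices $(y^+,y^-)$ is the gadget query with $a=\sum_t(y_t^++y_t^-)$ and $z=\sqrt r\,(y^--y^+)$.

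If all gadgets are closed, (F2) gives $\mathrm{OPT}\le hR-1/(2\sqrt k)$.

Now open gadget $i$. If the choices of its members sum to $(b,w)$, then by (F1) its maximum load is

$$hR+b+\sqrt r\,\|w\|_\infty\ \ge\ hR+b-\langle w,z^*\rangle\ \ge\ hR .$$

The hypothesis on $\varepsilon$ implies $\varepsilon\le1/(2\sqrt k\,hR)$, so no output is correct for both instances. With probability at least $1-0.01-0.05-0.05=0.89$, both instances are legal and the two runs coincide. The two error probabilities therefore sum to at least $0.89>2/3$, a contradiction. ∎

### 6.4 Proof of Theorem 3(b)

Use $m$ open gadgets on disjoint coordinate blocks $y^{(i)}\in\mathbb R^r$, and put $z^{(i)}=\sqrt m\,y^{(i)}$. For a member $c$ of gadget $i$, define

$$f_c(y)=\frac1{2\sqrt m}\max_{(b,w)\text{ an option of }c}\big(\langle w,z^{(i)}\rangle-b\big).$$

Any remaining functions are zero. All the functions are convex, nonnegative and 1-Lipschitz, and one gadget query answers a subgradient query. By (F1), they all vanish at the unit vector $y$ for which each $z^{(i)}$ is that gadget's $z^*$. Thus $F^*=0$.

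The output lies in the unit ball, so $\|z^{(i)}\|_2>5$ for at most $4\%$ of the gadgets. Hence, for a random $i$, with probability at least $1-0.04-0.05-0.05=0.86$ we have $\langle v_k,z^{(i)}\rangle\le5\theta$. In that case, summing links $1,\dots,k$ shows that the functions of gadget $i$ add up to at least

$$\frac1{2\sqrt m}\Big(\frac1{\sqrt k}-5\theta-k\kappa\Big)\ge\frac1{4\sqrt{mk}} .$$

By Markov's inequality, this holds for at least half of the gadgets with probability at least $0.72$. The error is then at least $\sqrt m/(8n\sqrt k)$. This exceeds $\varepsilon$, because $m\ge d/(4r)$. ∎

## 7. What remains open

For exact oracles and accuracy below $d/n$, our bounds do not match. In the range of Theorem 2(b), the number of calls per customer lies between $(d/(n\varepsilon))^{2/5}$ and $d/(n\varepsilon)$, up to logarithms.

Lowering the exponent $1$ would answer a question of Nisan [20], who asks for a perfect bipartite matching with $o(n^{3/2})$ demand queries. Take $d=n$, let $X_c$ be the simplex on the neighbors of left vertex $c$, and use the monotone norm $\sum_i\max\{|x_i|,\|x\|_1/n\}$. If a perfect matching exists, a $(1+\varepsilon)$-approximation yields a matching of size $(1-\varepsilon)n$. Each further augmentation costs $O(n)$ queries [20]. A bound $\tilde O(n/\varepsilon^a)$ with $a<1$ would therefore give $\tilde O(n^{1+a/(1+a)})$ queries.

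It is also open whether Theorem 1(a) can be achieved with the overhead of Theorem 1(b).
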